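\documentclass[12pt,reqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\osc}{\operatorname{osc}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}

\begin{document}
\title{First passage percolation on transitive graphs\\ and sharpness of the uniqueness transition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In \cite{Kesten} Kesten proves that first passage percolation on $\Z^d$ has a positive
time constant exactly when the weight measure gives mass less than $p_c$ to zero. In
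\cite{Gorski} Gorski suggests that on other graphs the uniqueness threshold $p_u$ should
take the place of $p_c$. In this paper the suggestion is confirmed for every transitive
graph: expected passage times grow linearly in some direction if the mass at zero is below
$p_u$, and sublinearly in all directions if it is above $p_u$. A strict monotonicity
theorem is proven in the same range.

These results follow from a sharpness theorem for Bernoulli percolation. On every
transitive graph and for every $p<p_u$, the smallest connection probability between two
vertices at distance at most $n$ decays exponentially in $n$. Moreover, on a nonamenable
unimodular transitive graph, either there is a unique infinite cluster, or the probability
that a random walk is in its initial cluster at time $n$ decays exponentially.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an infinite graph with graph distance $d$, and let $\nu$ be a probability
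measure on $[0,\infty)$. Give the edges independent weights with law $\nu$, and let
$T(x,y)$ be the infimal total weight of a path from $x$ to $y$. This is the first passage
percolation model of Hammersley and Welsh \cite{HW}; see \cite{ADH} for a survey.

The first thing to decide about the large scale geometry of $T$ is whether it degenerates.
On the lattice $\Z^d$, with weights of finite mean, Kesten \cite[Theorem 6.1]{Kesten} showed
that $\E T(x,y)$ is of order $d(x,y)$ if $\nu(\{0\})<p_c$ and is $o(d(x,y))$ otherwise. Most
of the theory concerns the first case. An example is the theorem of van den Berg and Kesten
\cite{vdBK}, refined in \cite{Marchand,Jacquet}, by which making the weights strictly more
variable strictly lowers the time constant.

Gorski \cite{Gorski} carried that theorem over to graphs of strict polynomial growth and to
quasi-trees. On quasi-trees he needs no condition on $\nu(\{0\})$, even though such graphs
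can have $p_c<1$. In \cite[Section 2.1]{Gorski} he takes this as evidence that the relevant
threshold is in general
\[
   p_u:=\inf\{p:\text{Bernoulli($p$) bond percolation has a.s.\ exactly one infinite cluster}\}.
\]
The difficulty lies between $p_c$ and $p_u$. There the edges of weight zero form infinitely
many infinite clusters, a path can go arbitrarily far for free, and counting paths gives no
lower bound on $T$. Our first result says that $p_u$ is nevertheless the right threshold,
with no assumption on the geometry of $G$ other than transitivity.

\begin{thm}\label{thm:fpp}
Let $G$ be a transitive graph and let $\nu$ have finite mean.
\begin{enumerate}
\item[(i)] If $\nu(\{0\})<p_u$, then
$\displaystyle\limsup_{d(x,y)\to\infty}\frac{\E T(x,y)}{d(x,y)}>0$.
If moreover $G$ is nonamenable and unimodular, and $(X_n)$ is an independent simple random
walk, then $\liminf_n T(X_0,X_n)/n>0$ almost surely.
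\item[(ii)] If $\nu(\{0\})>p_u$, then
$\displaystyle\lim_{d(x,y)\to\infty}\frac{\E T(x,y)}{d(x,y)}=0$.
\end{enumerate}
\end{thm}

All Cayley graphs are unimodular. Part (ii) is elementary, and the content of the theorem
is part (i). The $\limsup$ cannot be replaced by a $\liminf$; see Section \ref{sec:remarks}.

By (ii), no law dominated by $\nu$ can give a linear improvement in passage times once
$\nu(\{0\})>p_u$. Below $p_u$ we obtain strict monotonicity whenever the two laws differ at
a quantile smaller than $p_u$. Write $\tilde T$ for the passage time with weight law
$\tilde\nu$.

\begin{thm}\label{thm:strict}
Let $G$ be a transitive graph. Suppose that $\nu$ has finite mean and stochastically
dominates a law $\tilde\nu$ on $[0,\infty)$, and that
$\nu([0,t])<\min\{p_u,\tilde\nu([0,t])\}$ for some $t\ge0$. Then
\[
   \limsup_{d(x,y)\to\infty}\frac{\E T(x,y)-\E\tilde T(x,y)}{d(x,y)}>0 .
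\]
If $G$ is nonamenable and unimodular, then also $\E T(X_0,X_n)-\E\tilde T(X_0,X_n)\ge cn$
for some $c>0$ and all $n$.
\end{thm}

Both theorems come down to a question about Bernoulli percolation. Let $\tau_p(x,y)$ be the
probability that $x$ and $y$ are connected, and put
\[
   \kappa_p(n):=\min\{\tau_p(x,y):d(x,y)\le n\}.
\]
If there is a unique infinite cluster, then $\kappa_p$ is bounded away from zero by the
Harris inequality. Lyons and Schramm \cite{LS} for unimodular graphs, and Tang \cite{Tang}
in general, proved that $\kappa_p(n)\to0$ when $p<p_u$. Their theorems give no rate. The
main result of this paper is that the decay is always exponential, so that the transition at
$p_u$ is sharp.

\begin{thm}\label{thm:sharp}
Let $G$ be a transitive graph and let $p<p_u$. Then there are $c,C>0$ such that
$\kappa_p(n)\le Ce^{-cn}$ for all $n$.
\end{thm}

On nonamenable unimodular graphs the decay takes place in a typical direction, and the
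result holds at $p_u$ as well.

\begin{thm}\label{thm:walk}
Let $G$ be a nonamenable unimodular transitive graph and let $(X_n)$ be simple random walk.
Suppose that Bernoulli($q$) percolation almost surely does not have a unique infinite
cluster. Then there is $c>0$ such that
\[
   \E\,\tau_q(X_0,X_n)\le e^{-cn}\qquad\text{for all }n .
\]
\end{thm}

Exponential decay was previously known in several special situations. For $p<p_c$ it is
the classical sharpness theorem of Menshikov and of Aizenman and Barsky, proved for
transitive graphs in \cite{DCT}. At $p_c$ it is due to Schramm (see \cite{Kozma}) along
random walks on nonamenable unimodular graphs, and to Hutchcroft \cite{Hut16} for $\kappa_p$
on graphs of exponential growth. Schonmann \cite{Sch01} and Hutchcroft \cite{Hut19} obtained
it in part of the nonuniqueness phase, on highly nonamenable and on hyperbolic graphs
respectively. For groups with property (T), Theorem \ref{thm:walk} follows from the positive
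definiteness argument of \cite{LS}. Ab\'ert, Fr\k{a}czyk and Hayes \cite{AFH} study the
exponential rate in Theorem \ref{thm:walk} through their co-spectral radius, and consider
the threshold at which this rate vanishes. Theorem \ref{thm:walk} identifies that threshold
as $p_u$. Hutchcroft and Pan \cite{HP} proved that in the nonuniqueness phase the walk
visits each cluster finitely often. By Theorem \ref{thm:walk}, the time of its last visit to
its initial cluster has an exponential tail. We know of no earlier proof of Theorem
\ref{thm:sharp} or \ref{thm:walk} for general Cayley graphs.

The proof is modelled on a folklore fact about groups. If $H$ is a nonamenable, almost
malnormal subgroup of infinite index in $\Gamma$, then $\Gamma/H$ carries no invariant mean,
because $H$ acts with finite stabilizers on the cosets other than $H$. For us the clusters
play the role of the cosets. The nonamenability of $H$ becomes the presence of
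trifurcations, which we count as in Burton and Keane \cite{BK}. Malnormality becomes the
fact that two clusters which survive a sprinkling without merging come close to each other
only finitely often. This last observation goes back to H\"aggstr\"om, Peres and Schonmann
\cite{HPS}; we do not need Tim\'ar's stronger repulsion theorem \cite{TimarA}. Together
these give an isoperimetric inequality for the random walk on the space of clusters.

The paper is arranged as follows. Section \ref{sec:def} fixes notation and lists the results
we quote. Section \ref{sec:reduction} deduces Theorems \ref{thm:fpp} and \ref{thm:strict}
from Theorems \ref{thm:sharp} and \ref{thm:walk}. Section \ref{sec:fields} introduces
cluster fields and their basic properties. Theorem \ref{thm:walk} is proven in Section
\ref{sec:walk}. Theorem \ref{thm:sharp} is proven in Section \ref{sec:sharp}, where the
remaining work is the nonunimodular case. Section \ref{sec:rate} determines when the decay
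rate is continuous at $p_u$.

\section{Passage times and the uniqueness threshold}\label{sec:def}

Throughout, $G=(V,E)$ is an infinite, connected, locally finite, simple graph whose
automorphism group $\Gamma$ acts transitively on $V$. We write $D$ for its degree, $o$ for a
fixed vertex, and $B(x,k)$ for the ball of radius $k$ about $x$.

Let $U=(U_e)_{e\in E}$ be independent labels, uniform on $(0,1)$. The configuration
$\omega_p:=\{e:U_e\le p\}$ is Bernoulli($p$) percolation. Its components are the
\emph{$p$-clusters}, and $K_p(x)$ is the one containing $x$. We realize the weights as
$w(e)=Q(U_e)$, where $Q(u):=\inf\{s:\nu([0,s])\ge u\}$, and we define $\tilde Q$ and
$\tilde w$ from $\tilde\nu$ in the same way. Let
\[
   H_p(x,y):=\min\{|\pi\setminus\omega_p| : \pi\text{ a path from $x$ to $y$}\}.
\]

A function of labels and vertices is \emph{invariant} if it is unchanged when an element of
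$\Gamma$ is applied to all its arguments. We use the mass transport principle in its general
form \cite[Chapter 8]{LP}. There is a \emph{height function} $h:V\to\mathbb{R}$ with
$h(o)=0$ and with invariant differences $h(y)-h(x)$, such that every invariant
$F:V^2\to[0,\infty]$ satisfies
\begin{equation}\label{eq:mtp}
   \sum_{y}F(o,y)=\sum_y F(y,o)\,e^{h(y)} .
\end{equation}
The graph is \emph{unimodular} if $h\equiv0$. We let $(X_n)$ be the random walk, started at
$o$ and independent of $U$, with transition probabilities
\[
   P(x,y):=Z^{-1}e^{(h(y)-h(x))/2}\,\ind_{\{y\sim x\}},
\]
where the normalizing constant $Z$ does not depend on $x$. On a unimodular graph this is
simple random walk. In general
\begin{equation}\label{eq:rev}
   P(y,o)\,e^{h(y)}=P(o,y).
\end{equation}

Besides the Harris and BK inequalities and the ergodicity of $U$ under $\Gamma$, we quote
the following facts.
\begin{enumerate}
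\item[(F1)] For every $p>p_u$, $\omega_p$ has a.s.\ exactly one infinite cluster
\cite{HaP,Sch99}.
\item[(F2)] If $p<p_u$, then $\inf_{x,y}\tau_p(x,y)=0$ \cite{LS,Tang}. If $G$ is unimodular,
the same holds for every $p$ such that $\omega_p$ has more than one infinite cluster
\cite[Theorem 4.1]{LS}.
\item[(F3)] If $G$ is amenable, then $p_u=p_c$ \cite{BK}, \cite[Chapter 7]{LP}. If $p<p_c$,
then $\tau_p(x,y)\le e^{-cd(x,y)}$ for some $c>0$ and all $x,y$ \cite{DCT}.
\item[(F4)] If $G$ is nonamenable and unimodular, then the norm $\rho$ of $P$ on $\ell^2(V)$
is less than $1$ \cite[Chapter 6]{LP}, and $\omega_{p_c}$ has a.s.\ no infinite cluster
\cite{BLPS}.
\end{enumerate}

\subsection{Remarks on the condition $\nu(\{0\})<p_u$}\label{sec:remarks}

Above $p_c$ one cannot expect linear growth in every direction. The standard Cayley graph of
$\Z^2*\Z$ has infinitely many ends, so $p_u=1$. But if $\nu(\{0\})>1/2$, then $\E T$ is
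sublinear along the isometrically embedded copies of $\Z^2$, by Theorem \ref{thm:fpp}(ii).
For the same reason the minimum in the definition of $\kappa_p$ cannot be replaced by a
maximum over the sphere of radius $n$.

When $p_u=1$, the hypothesis on $t$ in Theorem \ref{thm:strict} just says that
$\tilde\nu\ne\nu$. When $p_u<1$, the theorem does not cover laws which differ only above the
quantile $p_u$. Nor do we treat the variability order of \cite{vdBK}.

Finally, the proof of Theorem \ref{thm:fpp}(ii) also applies when $\nu(\{0\})=p_u$ and
$\omega_{p_u}$ has a unique infinite cluster. We do not determine the growth of $T$ at $p_u$
in the other cases.

\section{Reduction to an upper bound on connection probabilities}\label{sec:reduction}

In this section we assume Theorems \ref{thm:sharp} and \ref{thm:walk}. The first lemma is a
form of the sprinkling inequality of \cite{ACCFR}.

\begin{lemma}\label{lem:sprinkle}
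Let $p<q<1$ and $\epsilon:=(q-p)/(1-p)$. Then $\E\,\epsilon^{H_p(x,y)}\le\tau_q(x,y)$ for
all $x,y$.
\end{lemma}
\begin{proof}
Given $\omega_p$, choose a path attaining $H_p(x,y)$. Each of its edges outside $\omega_p$
lies in $\omega_q$ with conditional probability $\epsilon$, independently of the others.
\end{proof}

\begin{lemma}\label{lem:gap}
Under the hypotheses of Theorem \ref{thm:strict}, there are $p<p_u$ and $c>0$ such that
$\E T(x,y)-\E\tilde T(x,y)\ge c\,\E H_p(x,y)$ for all $x,y$.
\end{lemma}
\begin{proof}
Choose $u$ and $p$ with $\nu([0,t])<u<p<\min\{p_u,\tilde\nu([0,t])\}$, and put
$\eta:=Q(u)-t>0$. We always have $\tilde w(e)\le w(e)$. If $U_e\in[u,p]$, then
$\tilde w(e)\le t\le w(e)-\eta$.

Let $\Lambda$ be a finite connected subgraph containing $x$ and $y$, and let $T_\Lambda$ and
$\tilde T_\Lambda$ be the passage times from $x$ to $y$ inside $\Lambda$. Let $\pi$ be the
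first self-avoiding path attaining $T_\Lambda$, in some fixed order. If $e\in\pi$ and we
lower $U_e$, then either no weight changes or every optimal path now uses $e$. Hence
$\Prob(e\in\pi\mid U_e=s)$ is nonincreasing in $s$, and so
\[
   \Prob(e\in\pi,\ U_e\in[u,p])\ge(p-u)\,\Prob(e\in\pi,\ U_e>p).
\]
Using $\pi$ as a competitor for $\tilde T_\Lambda$, we get
\[
   \E T_\Lambda-\E\tilde T_\Lambda\ge\eta\sum_e\Prob(e\in\pi,\ U_e\in[u,p])
   \ge\eta(p-u)\,\E|\pi\setminus\omega_p|\ge\eta(p-u)\,\E H_p(x,y).
\]
Now let $\Lambda$ increase to $G$ and use dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strict}]
Take $p$ from Lemma \ref{lem:gap} and fix $q\in(p,p_u)$. By Theorem \ref{thm:sharp} there are
$x_n,y_n$ with $d(x_n,y_n)\le n$ and $\tau_q(x_n,y_n)\le Ce^{-cn}$. Lemma \ref{lem:sprinkle}
and Jensen's inequality give $\E H_p(x_n,y_n)\ge c'n$ for large $n$. Since $H_p\le d$, this
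also forces $d(x_n,y_n)\to\infty$, and the first claim follows from Lemma \ref{lem:gap}.

If $G$ is nonamenable and unimodular, then Lemma \ref{lem:sprinkle} and Theorem
\ref{thm:walk} give
\begin{equation}\label{eq:Hwalk}
   \E\,\epsilon^{H_p(X_0,X_n)}\le e^{-cn},
\end{equation}
and the second claim follows in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fpp}]
The first claim of (i) is Theorem \ref{thm:strict} with $\tilde\nu=\delta_0$ and $t=0$. For
the second, choose $\delta>0$ with $p:=\nu([0,\delta])<p_u$, so that $T\ge\delta H_p$. The
bound \eqref{eq:Hwalk} holds for this $p$ and any $q\in(p,p_u)$. Hence
$\Prob(H_p(X_0,X_n)\le\beta n)\le\epsilon^{-\beta n}e^{-cn}$, which is summable for small
$\beta>0$. The Borel--Cantelli lemma finishes (i).

For (ii), the edges of weight zero have a unique infinite cluster by (F1). Let $\eta_k$ be
the probability that $B(o,k)$ misses this cluster, so that $\eta_k\to0$. If both $B(x,k)$
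and $B(y,k)$ meet the cluster, then $T(x,y)$ is at most the total weight of the edges in
these two balls. Otherwise we bound $T(x,y)$ by the weight of a fixed shortest path. Thus
\[
   \E T(x,y)\le 2D\,|B(o,k)|\,\E w(e)
      +d(x,y)\sup_{\Prob(A)\le2\eta_k}\E[w(e)\ind_A].
\]
The supremum tends to $0$ as $k\to\infty$, because $w(e)$ is integrable.
\end{proof}

\section{Cluster fields}\label{sec:fields}

\begin{defn}
Let $p\in[0,1)$. A \emph{$p$-field} is an invariant measurable real function $f(U;x,z)$ which
depends on $z$ only through $K_p(z)$. We regard $f_x:=f(U;x,\cdot)$ as a function on the
countable set of $p$-clusters. A \emph{kernel} is a $0$-field which does not depend on $U$.
\end{defn}

The $0$-clusters are single vertices, so a kernel is simply an invariant function on $V^2$.
With all sums over $p$-clusters $K$, put
\[
   \|f_x\|_1:=\sum_K|f_x(K)|,\qquad
   \langle f,g\rangle:=\E\sum_Kf_o(K)g_o(K),\qquad \|f\|^2:=\langle f,f\rangle .
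\]
We call $f$ \emph{integrable} if $\E\|f_o\|_1<\infty$. By transitivity, none of these
expectations depends on the choice of $o$.

The walk acts on fields by $(Pf)_x:=\sum_yP(x,y)f_y$. This operator is a contraction for
$\|\cdot\|$ by Jensen's inequality, and it is symmetric by \eqref{eq:mtp} and
\eqref{eq:rev}. The field $\xi_x(K):=\ind_{\{x\in K\}}$ satisfies $\|\xi\|=1$ and
\begin{equation}\label{eq:return}
   \langle P^n\xi,\xi\rangle=\E\,\tau_p(X_0,X_n).
\end{equation}
So we want to show that $P$ has norm less than $1$ on $p$-fields. Define
\[
   \cD(f):=\sum_yP(o,y)\,\E\|f_o-f_y\|_1 .
\]
Let $M:=\max_{y\sim o}P(o,y)^{-1}$, so that $M=D$ in the unimodular case. The triangle
inequality gives
\begin{equation}\label{eq:path}
   \E\|f_x-f_y\|_1\le M\,d(x,y)\,\cD(f).
\end{equation}

\subsection{Isoperimetry and the spectral gap}

The next lemma is Cheeger's argument.

\begin{lemma}\label{lem:cheeger}
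Suppose that $\alpha\in(0,2)$ and that
\begin{equation}\label{eq:iso}
   \alpha\,\E\|f_o\|_1\le\cD(f)
\end{equation}
for every nonnegative integrable $p$-field $f$. Then
$\E\,\tau_p(X_0,X_n)\le(1-\alpha^2/4)^{n/2}$ for all $n$. If instead \eqref{eq:iso} holds for
every nonnegative integrable kernel, then $P$ has norm at most $(1-\alpha^2/4)^{1/2}$ on
kernels.
\end{lemma}
\begin{proof}
Let $\|g\|<\infty$ and apply \eqref{eq:iso} to $f=g^2$. Since
$|g_o^2-g_y^2|=|g_o-g_y|\,|g_o+g_y|$, the Cauchy--Schwarz inequality gives
\[
   \alpha\|g\|^2\le\big(2\|g\|^2-2\langle Pg,g\rangle\big)^{1/2}
                   \big(2\|g\|^2+2\langle Pg,g\rangle\big)^{1/2}.
\]
Therefore $|\langle Pg,g\rangle|\le(1-\alpha^2/4)^{1/2}\|g\|^2$. As $P$ is symmetric, this
bounds its norm, and \eqref{eq:return} completes the proof.
\end{proof}

Let $\rho_0$ be the norm of $P$ on kernels. When $\rho_0<1$, a field with small $\cD(f)$ has
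nearly constant total mass. To express this, put
\[
   \osc(f):=\E\big|\,\|f_o\|_1-\E\|f_o\|_1\big| .
\]
For every event $A$, even one depending on additional randomness,
\begin{equation}\label{eq:decouple}
   \big|\,\E[\ind_A\|f_o\|_1]-\Prob(A)\,\E\|f_o\|_1\big|\le\osc(f).
\end{equation}
The following lemma is a version of the known spectral gap for functions of independent
labels; compare \cite{LN}.

\begin{lemma}\label{lem:poincare}
If $\rho_0<1$, then $\osc(f)\le\cD(f)/(1-\rho_0)$ for every integrable $p$-field $f$.
\end{lemma}
\begin{proof}
First let $\phi_x=\phi(U;x)$ be invariant and square integrable, with mean zero. Take the
Hoeffding decomposition $\phi_x=\sum_S\phi_x^S$ over nonempty finite sets $S\subset E$. Here
$\phi^S_x$ is the projection of $\phi_x$ onto the functions of $(U_e)_{e\in S}$ which have
mean zero in each variable separately. These spaces of functions are mutually orthogonal and
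are permuted by $\Gamma$. Let $c(x,S)$ be the $L^2$ norm of $\phi_x^S$, let $V(S)$ be the set
of endpoints of edges in $S$, and put
\[
   b(x,z):=\bigg(\sum_{S:\,z\in V(S)}\frac{c(x,S)^2}{|V(S)|}\bigg)^{1/2}.
\]
Then $b$ is a kernel with $\|b\|^2=\E\phi_o^2$. By Cauchy--Schwarz, used twice,
\[
   \E[\phi_o\phi_y]\le\sum_Sc(o,S)c(y,S)
   =\sum_z\sum_{S:\,z\in V(S)}\frac{c(o,S)c(y,S)}{|V(S)|}\le\sum_zb(o,z)b(y,z).
\]
Hence $\sum_yP(o,y)\,\E[\phi_o\phi_y]\le\langle Pb,b\rangle\le\rho_0\,\E\phi_o^2$.

Now let $A_x^t:=\{\|f_x\|_1>t\}$ and $s_t:=\Prob(A_o^t)$. Taking $\phi_x=\ind_{A_x^t}-s_t$
gives
\[
   \sum_yP(o,y)\,\Prob(A_o^t\,\triangle\,A_y^t)\ge(1-\rho_0)\cdot2s_t(1-s_t).
\]
Integrate over $t>0$. The left side becomes
$\sum_yP(o,y)\,\E\big|\|f_o\|_1-\|f_y\|_1\big|$, which is at most $\cD(f)$. The integral of
$2s_t(1-s_t)$ is the mean absolute difference of two independent copies of $\|f_o\|_1$, which
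is at least $\osc(f)$ by Jensen's inequality.
\end{proof}

\subsection{Anchored clusters}

A \emph{system of classes} is a random family of disjoint subsets of $V$ whose joint law with
$U$ is $\Gamma$-invariant. We write $\cC(x)$ for the class containing $x$, which is empty if
there is none. For a class $\cC$ and a cluster $K$, let
\[
   N(\cC,K):=\{z\in\cC:d(z,K)=d(\cC,K)\}.
\]
This set is nonempty. We say that $K$ is \emph{anchored} to $\cC$ if it is finite.

Let $f$ be a nonnegative integrable field. We let $a(x)$ be the mass that $f_x$ puts on
clusters anchored to $\cC(x)$, and we spread the mass of each such cluster evenly over its
anchor points. That is,
\[
   a(x):=\sum_{K\text{ anchored to }\cC(x)}f_x(K),\qquad
   F(x,z):=\sum_{K\text{ anchored to }\cC(x)}f_x(K)\,
      \frac{\ind_{\{z\in N(\cC(x),K)\}}}{|N(\cC(x),K)|}.
\]
Both are zero if $\cC(x)=\emptyset$. The function $F(x,z)$ vanishes unless $x$ and $z$ lie in
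a common class, and
\begin{equation}\label{eq:F}
   \sum_zF(x,z)=a(x)\le\|f_x\|_1,\qquad
   \sum_z|F(x,z)-F(y,z)|\le\|f_x-f_y\|_1\quad\text{for }y\in\cC(x).
\end{equation}

\begin{lemma}\label{lem:anchor}
Let $p<q$, and let $f$ be a nonnegative integrable $p$-field. Suppose that each class lies in
a $p$-cluster, and that the classes are determined by $(U_e\wedge p)_{e\in E}$ together with
randomness independent of $U$. Then almost surely, whenever $\cC(x)$ and $\cC(y)$ are
nonempty and $y\notin K_q(x)$,
\[
   \|f_x\|_1\le a(x)+a(y)+\|f_x-f_y\|_1 .
\]
\end{lemma}
\begin{proof}
Condition on $(U_e\wedge p)_{e\in E}$ and on the additional randomness. This determines the
classes and the $p$-clusters, and each edge outside $\omega_p$ belongs to $\omega_q$
independently with probability $(q-p)/(1-p)$. If $K$ is not anchored to $\cC$, then by local
finiteness there are infinitely many disjoint paths of length $d(\cC,K)$ from $\cC$ to $K$.
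Almost surely one of them lies in $\omega_q$.

There are only countably many pairs $(\cC,K)$. So almost surely, for every $x$ with
$\cC(x)\neq\emptyset$, every $p$-cluster outside $K_q(x)$ is anchored to $\cC(x)$. If
$y\notin K_q(x)$, then each $p$-cluster lies outside $K_q(x)$ or outside $K_q(y)$. The
$f_x$-mass of the first kind is at most $a(x)$. The $f_x$-mass of the second kind is at most
$a(y)+\|f_x-f_y\|_1$.
\end{proof}

\subsection{Separated trifurcations}

If $G$ is unimodular, call a set of vertices \emph{large} if it is infinite. If $G$ is not
unimodular, call it \emph{large} if $h$ is unbounded above on it. In either case, a finite
union of sets is large if and only if one of the sets is. The \emph{branches} of $x$ in
$\omega_r$ are the components that remain when $x$ is removed from $K_r(x)$. Let $W_r$ be the
set of vertices having at least three large branches in $\omega_r$.

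\begin{lemma}\label{lem:separated}
Let $r\le q$. Suppose that $K_r(o)$ is large with positive probability and that
$\inf_{x,y}\tau_q(x,y)=0$. Then there is a vertex $v$ such that the event
\[
   A:=\{o\in W_r,\ v\in W_r,\ v\notin K_q(o)\}
\]
has positive probability.
\end{lemma}
\begin{proof}
The hypotheses force $0<r<1$. By ergodicity, the number of large $r$-clusters is almost
surely a nonzero constant. It is not $1$, since then the Harris inequality would give
$\tau_q(x,y)\ge\Prob(K_r(o)\text{ is large})^2$ for all $x,y$. It is not $2$, since opening
all edges of a ball that meets both clusters would reduce it to $1$ with positive
probability.

So some ball $B$ meets three large clusters with positive probability. Hence there are edges
$u_iv_i$, $i=1,2,3$, with $u_i\in B$ and $v_i\notin B$, such that with positive probability
the $v_i$ lie in three distinct large components of $\omega_r$ restricted to $V\setminus B$.
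This event depends only on edges with no endpoint in $B$. Independently, with positive
probability, the open edges meeting $B$ are exactly the $u_iv_i$ and the edges of a fixed
minimal tree in $B$ containing $u_1,u_2,u_3$. These edges form a tripod whose center belongs
to $W_r$. Thus $\Prob(o\in W_r)>0$.

Approximating $\{o\in W_r\}$ by events depending on the labels in a ball shows that
\[
   \Prob(o,v\in W_r)\to\Prob(o\in W_r)^2\qquad\text{as }d(o,v)\to\infty .
\]
On the other hand, $\tau_q(o,v)\to0$ along some sequence of vertices $v$, which must tend to
infinity. Any sufficiently late term of this sequence will do.
\end{proof}

\section{Proof of Theorem \ref{thm:walk}}\label{sec:walk}

In this section $G$ is nonamenable and unimodular. For a $0$-field $b$, the mass transport
principle, applied to $|b|$, gives
\begin{equation}\label{eq:kernel}
   |\langle P^nb,b\rangle|\le\E\sum_{x,y}P^n(x,y)\,|b(x,o)|\,|b(y,o)|
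   \le\rho^n\,\E\sum_xb(x,o)^2=\rho^n\|b\|^2 .
\end{equation}
In particular $\rho_0\le\rho<1$.

The heart of the proof is that, at a trifurcation, a slowly varying field can put very little
mass on anchored clusters. We use the following form of the counting argument of \cite{BK}.

\begin{lemma}\label{lem:count}
For every finite $S\subset V$, the number of vertices in $S\cap W_r$ is at most the number of
edges of $\omega_r$ with exactly one endpoint in $S$.
\end{lemma}
\begin{proof}
We may treat the components of $S$ in $\omega_r$ separately, so assume that $S$ is connected.
Take a spanning tree of $S$ in $\omega_r$. Attach to it one new leaf for each open edge
leaving $S$, and let $\mathcal{T}$ be the smallest subtree containing all the new leaves.

If $x\in S\cap W_r$, then there are infinite open paths from $x$ into three different
branches. The edges by which they first leave $S$ give three new leaves, and $x$ separates
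these from one another in the tree. So $x$ has degree at least $3$ in $\mathcal{T}$. A finite
tree has no more vertices of degree at least $3$ than it has leaves.
\end{proof}

\begin{prop}\label{prop:key}
Take the $r$-clusters as classes. Then every nonnegative integrable field $f$ satisfies
\[
   \E\big[\ind_{\{o\in W_r\}}\,a(o)\big]\le\frac D2\,\cD(f).
\]
\end{prop}
\begin{proof}
By mass transport and \eqref{eq:F}, $\E\sum_xF(x,o)=\E a(o)<\infty$. So almost surely the set
$\{x:F(x,o)>t\}$ is finite for every $t>0$. Apply Lemma \ref{lem:count} to this set and
integrate over $t$ to obtain
\[
   \sum_{x\in W_r}F(x,o)\le\frac12\sum_x\ \sum_{y:\,xy\in\omega_r}|F(x,o)-F(y,o)| .
\]
Take expectations and apply mass transport to both sides. This gives
\[
   \E\Big[\ind_{\{o\in W_r\}}\sum_zF(o,z)\Big]
   \le\frac12\,\E\sum_{y:\,oy\in\omega_r}\ \sum_z|F(o,z)-F(y,z)| .
\]
By \eqref{eq:F}, the left side is the quantity we want to bound, and the right side is at
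most $\frac12\sum_{y\sim o}\E\|f_o-f_y\|_1=\frac D2\cD(f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:walk}]
Suppose first that all $q$-clusters are finite. This case is Schramm's lemma \cite{Kozma}.
The $0$-field $b(x,z):=\ind_{\{z\in K_q(x)\}}|K_q(x)|^{-1/2}$ has $\|b\|=1$ and
$\langle P^nb,b\rangle=\E\,\tau_q(X_0,X_n)$, so \eqref{eq:kernel} applies.

Otherwise there is more than one infinite $q$-cluster. Then $\inf_{x,y}\tau_q(x,y)=0$ by
(F2), and $q>p_c$ by (F4). Fix $r\in(p_c,q)$, and let $v$ and $A$ be given by Lemma
\ref{lem:separated}. Take the $r$-clusters as classes. Let $p\in[r,q)$, and let $f$ be a
nonnegative integrable $p$-field. By Lemma \ref{lem:anchor}, Proposition \ref{prop:key} and
\eqref{eq:path},
\begin{align*}
   \E[\ind_A\|f_o\|_1]
   &\le\E[\ind_{\{o\in W_r\}}a(o)]+\E[\ind_{\{v\in W_r\}}a(v)]+\E\|f_o-f_v\|_1\\
   &\le D\,\big(1+d(o,v)\big)\,\cD(f).
\end{align*}
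Combining this with \eqref{eq:decouple} and Lemma \ref{lem:poincare}, we find that
\eqref{eq:iso} holds with
\[
   \alpha:=\frac{\Prob(A)}{D\,(1+d(o,v))+(1-\rho)^{-1}} .
\]
Lemma \ref{lem:cheeger} now gives $\E\,\tau_p(X_0,X_n)\le(1-\alpha^2/4)^{n/2}$.

The constant $\alpha$ does not depend on $p\in[r,q)$. Almost surely, every finite path in
$\omega_q$ lies in $\omega_p$ for some $p<q$, so $\tau_p(x,y)\uparrow\tau_q(x,y)$ as
$p\uparrow q$. The same bound therefore holds at $q$.
\end{proof}

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

If $G$ is amenable, the theorem is (F3). If $G$ is nonamenable and unimodular, it follows
from Theorem \ref{thm:walk}, because $\kappa_p(n)\le\E\,\tau_p(X_0,X_n)$. For the rest of
this section $G$ is not unimodular, so that ``large'' means ``of unbounded height''. We use
separate arguments according to whether large clusters exist.

\subsection{Clusters of bounded height}

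Here we adapt the argument of Duminil-Copin and Tassion \cite{DCT}, with sets of bounded
height in place of finite sets.

\begin{prop}\label{prop:bounded}
Suppose that $0<p<q<1$ and that $K_q(o)$ is almost surely not large. Then
$\kappa_p(n)\le Ce^{-cn}$ for some $c,C>0$.
\end{prop}
\begin{proof}
Let $\psi_s(t)$ be the probability that $K_t(o)$ meets $\{h\ge s\}$. Call $S\subset V$
\emph{admissible} if $o\in S$ and $\sup_Sh<\infty$. For such $S$ put
\[
   \varphi_t(S):=t\sum_{x\in S}\ \sum_{y\sim x,\ y\notin S}
      \Prob(o\text{ is connected to $x$ in $\omega_t$ inside }S).
\]
This quantity is nondecreasing in $t$.

We claim that $\varphi_p(S)<1$ for some admissible $S$. Suppose not, and fix $s>0$ and
$t\in[p,q)$. Let $\cS$ be the set of vertices not connected to $\{h\ge s\}$ in $\omega_t$. It
can be found by exploring the clusters that meet $\{h\ge s\}$, so given $\cS$, the edges
inside $\cS$ are still independent with parameter $t$. With probability $1-\psi_s(t)$ we have
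$o\in\cS$, and then $\cS$ is admissible. In that case, every edge $xy$ with $y\notin\cS$ and
with $x$ connected to $o$ inside $\cS$ is closed, and opening it connects $o$ to
$\{h\ge s\}$. So the number $m$ of closed edges with this last property satisfies
$\E m\ge1-\psi_s(t)$.

Since $\psi_s(t+\delta)-\psi_s(t)\ge\E[1-(1-\delta)^m]$, Fatou's lemma gives
$\psi_s'(t)\ge1-\psi_s(q)$ wherever the derivative exists. As $\psi_s$ is nondecreasing, it
follows that
\[
   \psi_s(q)\ge(q-p)\big(1-\psi_s(q)\big).
\]
This is impossible for large $s$, because $\psi_s(q)\to0$. The claim is proven.

Take $S$ as in the claim, and choose $L>0$ with $h\le L$ on $S$ and on its neighbors. For
$s>L$, an open path from $o$ to $\{h\ge s\}$ must leave $S$. Splitting the path at its first
exit and using the BK inequality and transitivity, we get
$\psi_s(p)\le\varphi_p(S)\,\psi_{s-L}(p)$. So $\psi_s(p)$ decays exponentially in $s$.

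Finally, since $h\not\equiv0$, there is $\Delta>0$ such that every vertex has a neighbor
which is higher by $\Delta$. Hence $B(o,n)$ contains a vertex of height $n\Delta$, and
$\kappa_p(n)\le\psi_{n\Delta}(p)$.
\end{proof}

\subsection{Clusters of unbounded height}

\begin{prop}\label{prop:unbounded}
Suppose that $p<q<p_u$ and that $K_p(o)$ is large with positive probability. Then
$\E\,\tau_p(X_0,X_n)\le e^{-cn}$ for some $c>0$.
\end{prop}

Two steps of Section \ref{sec:walk} need to be replaced. Lemma \ref{lem:count} does not
account for the factor $e^h$ in \eqref{eq:mtp}, and we do not yet know that $\rho_0<1$. To
deal with both, we compare only trifurcations of similar height, an idea used by Tim\'ar
\cite{TimarB}.

Write $W:=W_p$. By (F2), Lemma \ref{lem:separated} applies with $r=p$ and gives a vertex $v$
and an event $A$. In particular $\Prob(o\in W)>0$. Let $u$ be uniform on $[0,1)$ and
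independent of $U$, and put $\sigma(x):=\lfloor h(x)+u\rfloor$. The joint law of $U$ and the
differences $\sigma(y)-\sigma(x)$ is $\Gamma$-invariant. Define classes by
\[
   \cC(x):=\{y\in W\cap K_p(x):\sigma(y)=\sigma(x)\}\qquad\text{for }x\in W,
\]
and $\cC(x):=\emptyset$ for $x\notin W$. Heights within a class differ by less than $1$.

\begin{lemma}\label{lem:branches}
Almost surely, for every $x\in W$, every large branch of $x$ meets $\cC(x)$.
\end{lemma}
\begin{proof}
Call a large branch of $x\in W$ \emph{empty} if it misses $\cC(x)$. Suppose that $x\ne x'$
are in the same class and have empty branches $B$ and $B'$. The set $B\cup\{x\}$ is connected
and avoids $x'$, so it lies in one branch of $x'$. That branch contains $x$, so it is not
$B'$. Hence $B\cap B'=\emptyset$.

Fix $j\ge1$. Let $\Phi(y,x)$ be the probability that $y$ lies in an empty branch of $x$ and
that $\sigma(y)-\sigma(x)=j$. By the previous paragraph, $\sum_x\Phi(o,x)\le1$. Also
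$\Phi(y,o)=0$ unless $h(y)>j-1$. So \eqref{eq:mtp} gives $\sum_y\Phi(y,o)\le e^{1-j}$. By the
Borel--Cantelli lemma, the empty branches of $o$ almost surely have bounded height. Since
empty branches are large by definition, there are none.
\end{proof}

Call $x\in W$ \emph{$k$-good} if three of its branches meet $\cC(x)\cap B(x,k)$, and
\emph{$k$-bad} otherwise. By Lemma \ref{lem:branches},
\[
   \beta_k:=\Prob(o\in W\text{ and $o$ is $k$-bad})\to0\qquad\text{as }k\to\infty .
\]
The next lemma replaces Proposition \ref{prop:key}.

\begin{lemma}\label{lem:key2}
For each $k$ there is $C_k<\infty$ such that, for every nonnegative integrable $p$-field or
kernel $f$,
\[
   \E a(o)\le15\,\beta_k\,\E\|f_o\|_1+15\osc(f)+C_k\,\cD(f).
\]
\end{lemma}
\begin{proof}
Let $S$ be a nonempty finite subset of a class $\cC$, and take a minimal subtree of
$\omega_p$ containing $S$. Its leaves belong to $S$. Any point of $S$ with three branches
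meeting $S$ has degree at least $3$ in this tree. Such points are no more numerous than the
leaves, so they make up at most half of $S$. Every other point of $S$ is either $k$-bad or
within distance $k$ of $\cC\setminus S$. Therefore
\begin{equation}\label{eq:count2}
   |S|\le2\,\#\{x\in S:x\text{ is $k$-bad}\}
      +2\,\#\{(x,y)\in S\times(\cC\setminus S):d(x,y)\le k\}.
\end{equation}

Suppose that $\Phi(x,z)\ge0$ is random, has invariant expectation, and vanishes unless
$z\in\cC(x)$. Then \eqref{eq:mtp} shows that
\begin{equation}\label{eq:approxmtp}
   e^{-1}\,\E\sum_z\Phi(o,z)\le\E\sum_x\Phi(x,o)\le e\,\E\sum_z\Phi(o,z).
\end{equation}
In particular $\sum_xF(x,o)<\infty$ almost surely. So we may apply \eqref{eq:count2} to
$S=\{x:F(x,o)>t\}$ and integrate over $t>0$. This gives
\[
   \sum_xF(x,o)\le2\sum_{x\ k\text{-bad}}F(x,o)
      +2\sum_x\ \sum_{y\in\cC(x)\cap B(x,k)}|F(x,o)-F(y,o)| .
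\]
Take expectations, and apply \eqref{eq:approxmtp} and \eqref{eq:F} to each term. We obtain
\[
   \E a(o)\le2e^2\,\E\big[\ind_{\{o\text{ is $k$-bad}\}}\|f_o\|_1\big]
      +2e^2\sum_{y\in B(o,k)}\E\|f_o-f_y\|_1 .
\]
Since $2e^2<15$, the lemma follows from \eqref{eq:decouple} and \eqref{eq:path}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unbounded}]
We apply Lemma \ref{lem:key2} twice. First let $f$ be a nonnegative integrable kernel. Then
$\|f_o\|_1$ is deterministic, so $\osc(f)=0$. A single vertex is anchored to every class, so
$\E a(o)=\Prob(o\in W)\,\|f_o\|_1$. Choosing $k$ with $30\beta_k\le\Prob(o\in W)$, we see that
\eqref{eq:iso} holds for kernels with some $\alpha>0$. Hence $\rho_0<1$ by Lemma
\ref{lem:cheeger}, and Lemma \ref{lem:poincare} is available.

Now let $f$ be a nonnegative integrable $p$-field. By \eqref{eq:decouple}, Lemma
\ref{lem:anchor}, \eqref{eq:path} and Lemma \ref{lem:key2},
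\begin{align*}
   \Prob(A)\,\E\|f_o\|_1
   &\le\osc(f)+2\,\E a(o)+M\,d(o,v)\,\cD(f)\\
   &\le30\,\beta_k\,\E\|f_o\|_1+31\osc(f)+\big(2C_k+M\,d(o,v)\big)\,\cD(f).
\end{align*}
Choose $k$ with $60\beta_k\le\Prob(A)$, and bound $\osc(f)$ by Lemma \ref{lem:poincare}. Then
\eqref{eq:iso} holds for $p$-fields with some $\alpha>0$, and Lemma \ref{lem:cheeger}
completes the proof.
\end{proof}

\subsection{Conclusion of the proof}

Let $G$ be nonunimodular and let $p<p_u$. We may assume that $p>0$. Choose $p<p'<q<p_u$. If
$K_{p'}(o)$ is almost surely not large, then Proposition \ref{prop:bounded} applies to the
pair $p<p'$. Otherwise Proposition \ref{prop:unbounded} applies to the pair $p'<q$, and
\[
   \kappa_p(n)\le\kappa_{p'}(n)\le\E\,\tau_{p'}(X_0,X_n)\le e^{-cn}.
\]
This proves Theorem \ref{thm:sharp}. \qed

\section{The decay rate at the uniqueness threshold}\label{sec:rate}

Let $G$ be nonamenable and unimodular, and let $p\in(0,1]$. By the Harris inequality and the
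Markov property, the sequence $\E\,\tau_p(X_0,X_n)$ is supermultiplicative. So the decay rate
\[
   \lambda(p):=\lim_{n\to\infty}-\frac1n\log\E\,\tau_p(X_0,X_n)
   =\inf_{n\ge1}-\frac1n\log\E\,\tau_p(X_0,X_n)
\]
exists. Because Theorem \ref{thm:walk} includes the point $p_u$, it tells us whether this
rate vanishes continuously.

\begin{cor}
We have $\lambda(p)=0$ if and only if $\omega_p$ has almost surely a unique infinite cluster.
Moreover, $\lambda(p)\to0$ as $p\uparrow p_u$ if and only if $\omega_{p_u}$ has almost surely
a unique infinite cluster.
\end{cor}
\begin{proof}
If the infinite cluster is unique, then $\tau_p$ is bounded below, so $\lambda(p)=0$.
Otherwise $\lambda(p)>0$ by Theorem \ref{thm:walk}. Each function in the infimum above is
nonincreasing and left continuous in $p$. Exchanging the infima over $n$ and over $p<p_u$
therefore gives $\lim_{p\uparrow p_u}\lambda(p)=\lambda(p_u)$.
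\end{proof}

Both behaviors occur. There is a unique infinite cluster at $p_u$ on one-ended nonamenable
planar transitive graphs \cite{BS}, so there $\lambda$ vanishes continuously. There is not on
Cayley graphs of infinite groups with property (T) \cite{LS}, so there $\lambda$ jumps from a
positive value to zero.

\end{document}
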